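\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mt}{\widetilde{M}}
\newcommand{\ft}{\widetilde{\Phi}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\OB}{\overline{\mathcal{O}}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\lo}{lo}
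\DeclareMathOperator{\hi}{hi}

\begin{document}

\title[Quasigeodesic flows in closed $3$-manifolds]{A Characterization of Quasigeodesic Anosov and Pseudo-Anosov Flows in Closed $3$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chanda and Fenley proved that the generalized Franks-Williams flows are quasigeodesic. We give a necessary and sufficient condition that applies to every Anosov or pseudo-Anosov flow in every closed $3$-manifold: the flow is quasigeodesic if and only if no free homotopy class contains infinitely many periodic orbits. In that case it is uniformly quasigeodesic. For an Anosov flow assembled from hyperbolic plugs, the property depends only on the plugs and not on the gluing maps.
\end{abstract}

\maketitle

\section*{Introduction}

A flow on a closed manifold is \emph{quasigeodesic} when, along each flow line in the universal cover, length is bounded by an affine function of distance. It is \emph{uniformly} quasigeodesic when one affine function serves for all flow lines. For Anosov and pseudo-Anosov flows in dimension three, this property ties the dynamics to the large scale geometry of the manifold, and one would like to know exactly which flows have it.

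In hyperbolic manifolds there is a good answer. Fenley found Anosov flows that are not quasigeodesic \cite{Fen94}, while Fenley and Mosher found many pseudo-Anosov flows that are \cite{FM01}. Fenley then proved that a pseudo-Anosov flow in a closed hyperbolic $3$-manifold is quasigeodesic exactly when the number of closed orbits in a free homotopy class is uniformly bounded \cite{Fen16}. For Anosov flows in these manifolds, he showed that this happens exactly when the flow is not $\RR$-covered \cite{Fen22}. Uniformity is automatic in hyperbolic manifolds, by a result of Calegari \cite{Cal06}.

Much less is known in the presence of tori. Suspensions are quasigeodesic \cite{Zeg93}. Barthelm\'e and Fenley showed that an $\RR$-covered Anosov flow is not quasigeodesic if the manifold has an atoroidal piece \cite{BF17}. Chanda and Fenley \cite{CF22} proved the quasigeodesic property for Anosov flows in Seifert manifolds. Their main theorem proves it for the \emph{generalized Franks-Williams flows}, which are glued from attracting and repelling plugs obtained by DA operations on suspensions, as in \cite{FW80}. To our knowledge, these are the only Anosov flows in non-geometric manifolds previously shown to be quasigeodesic.

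In this article we treat all flows and all closed manifolds. A \emph{periodic orbit} is allowed to run several times around a closed orbit.

\begin{theorem}\label{main}
Let $\Phi$ be an Anosov or pseudo-Anosov flow in a closed $3$-manifold $M$. The following are equivalent:
\begin{enumerate}
\item $\Phi$ is quasigeodesic;
\item $\Phi$ is uniformly quasigeodesic;
\item every free homotopy class of $M$ contains only finitely many periodic orbits of $\Phi$.
\end{enumerate}
\end{theorem}

For flows built from hyperbolic plugs \cite{BBY17}, the condition can be checked one plug at a time.

\begin{corollary}\label{plugs}
Let $\Phi$ be an Anosov flow, transverse to disjoint embedded tori that cut $M$ into plugs $M_1,\dots,M_k$. Then $\Phi$ is uniformly quasigeodesic if and only if, for each $i$, every free homotopy class of $M_i$ contains only finitely many of the periodic orbits lying in $M_i$.
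\end{corollary}

This contains the main theorem of \cite{CF22}. It also covers transitive examples, such as the Bonatti-Langevin flow, and all totally periodic Anosov flows in graph manifolds; see Section \ref{S6}.

\begin{remark}
Theorem \ref{main} assumes nothing about transitivity, the JSJ decomposition of $M$, or transversality of the JSJ tori to the flow. Condition (3) also requires no uniform bound. So for flows with singular orbits, the implication (3)$\Rightarrow$(2) strengthens the criterion of \cite{Fen16} even in hyperbolic manifolds.
\end{remark}

\subsection*{Some ideas on the proof of Theorem \ref{main}}

The implication (1)$\Rightarrow$(3) is elementary, and is a variation on Fenley's argument for hyperbolic manifolds. The work is in (3)$\Rightarrow$(2). We have neither the Morse Lemma nor a model metric as in \cite{CF22}.

Instead we look for small open sets such that the time a flow segment spends in them is at most linear in the distance between its endpoints. We show that an orbit passes through such a set if its stable and unstable leaves generate finite and distinct chains of perfect fits. These chains, and their dynamics on the circle at infinity, are central in \cite{Fen16}. We estimate distance by counting nested neighborhoods, an idea that comes from Bowditch's annulus systems \cite{Bow98}. The new point is that the count needs information about one orbit only, and no convergence group action.

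A recurrent orbit with an infinite chain yields an infinite chain of lozenges; compare Theorems B and C of \cite{Fen16}. We study whether the chain links its translates, a dichotomy parallel to the one used for walls in \cite{Fen22}. Under condition (3), either the orbit crosses a Birkhoff torus, which again gives a linear bound, or it is one of finitely many closed orbits homotopic into the JSJ tori.

So an inefficient flow segment spends nearly all its time following those closed orbits. The danger is that its displacements along different tori and Seifert fibers cancel. We show that (3) makes the relevant slopes independent, which rules this out.

\section{Preliminaries}\label{S1}

Throughout, $M$ is closed and connected, $G=\pi_1(M)$, and $\Phi$ is a pseudo-Anosov flow as in \cite{FM01,BM25}. Singular orbits have at least three prongs, and there may be none. Flow lines have continuous nonzero velocity, so time and length are comparable. A \emph{flow segment} $\sigma$ is a compact piece of a flow line of the lifted flow $\ft$ in $\mt$. We write $|\sigma|$ for its duration and $d(\sigma)$ for the distance between its endpoints. Thus $\Phi$ is uniformly quasigeodesic if there is $C$ with $|\sigma|\le C\,d(\sigma)+C$ for all $\sigma$.

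Flows orbit equivalent to suspension Anosov flows satisfy all three conditions of Theorem \ref{main}. \emph{We exclude them from now on.}

The space $\OO$ of flow lines of $\ft$ is a plane, and the projection $\Theta:\mt\to\OO$ is a trivial $\RR$-bundle \cite{FM01}. We identify a point of $\OO$ with its flow line. The stable and unstable leaves of $x\in\OO$ are denoted by $s(x)$ and $u(x)$. A leaf is \emph{regular} if it has no singular point. A point or leaf is \emph{periodic} if it has nontrivial stabilizer in $G$. Condition (3) says that the fixed points in $\OO$ of each $g\neq1$ project to finitely many closed orbits. We call such a flow \emph{homotopically finite}.

A \emph{half-plane} is the closure of a complementary component of a leaf, and its boundary is a \emph{face}. A \emph{ray} is a properly embedded half-line in a leaf. A \emph{rectangle} is an embedded copy of $[0,1]^2$ with stable horizontal segments and unstable vertical segments; it may have singular points on its boundary. Two rays make a \emph{perfect fit} if they have subrays that are the two noncompact sides of a properly embedded rectangle with one corner removed. Up to subrays, a ray makes at most one perfect fit on each side. A \emph{lozenge} is the interior of a properly embedded rectangle with two opposite corners removed. It has two \emph{corners} and four \emph{sides}, which are rays.

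We now list the known results that we use. The book \cite{BM25} is a general reference.

\begin{property}\label{hyp}\leavevmode
\begin{enumerate}
\item A stable and an unstable leaf meet at most once. A quadrilateral formed by two stable and two unstable leaves bounds a rectangle.
\item Singular leaves are periodic. A periodic leaf contains a unique periodic point, and they have the same infinite cyclic stabilizer. If $g\ne1$ fixes $y$ and all rays at $y$, then $g$ expands one leaf of $y$ and contracts the other.
\item Given a rectangle $R$, a compact set $K\subset\mt$ and $\epsilon>0$, there is $t_0$ with the following property. If $p\in K$, and $\Theta(p),z\in R$ lie on one stable (resp.\ unstable) leaf, then $\ft_t(p)$ is within $\epsilon$ of the flow line $z$ for all $t\ge t_0$ (resp.\ $t\le -t_0$).
\item (Closing lemma.) If $x$ is not singular and $h_nx\to x$ for distinct $h_n\in G$, then for large $n$ there are fixed points $y_n$ of $h_n$ with $y_n\to x$.
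\item \cite[Theorem 4.10]{Fen99} There is no product region. That is, there is no nondegenerate segment in a leaf such that the transverse rays leaving it on one side all cross exactly the same leaves.
\item \cite[Corollary 4.3.4]{BM25} There is no triple ideal quadrilateral. That is, no trivially foliated region is bounded by four leaves making three perfect fits and one true corner.
\end{enumerate}
\end{property}

Consider the graph whose vertices are the points of $\OO$ and whose edges are the lozenges, and let $\TT(y)$ be the component of $y$. A \emph{line} is a bi-infinite path without backtracking in this graph. It is \emph{scalloped} if consecutive lozenges always share a side, and these sides are all stable or all unstable. The lozenges and shared sides then form a trivially foliated open set, a \emph{scalloped region}, whose stabilizer is virtually $\ZZ^2$.

\begin{property}[\cite{Fen99}, {\cite[Sections 5 and 6]{BaF13}}]\label{trees}\leavevmode
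\begin{enumerate}
\item For periodic $y$, the graph $\TT(y)$ is a locally finite tree. It contains all fixed points of all nontrivial elements of $\Stab(y)$. An element fixing $y$ and its rays fixes every vertex and its rays. Leaves through distinct vertices are disjoint. The lozenges of $\TT(y)$ are disjoint from these leaves and from each other.
\item A subgroup $A\cong\ZZ^2$ of $G$ preserves a line in such a tree, and acts on it by translations with infinite cyclic kernel. Either this line is unique, or there are exactly two and both are scalloped. We call these lines and their lozenges \emph{toral}.
\item Such a line is the projection of a properly embedded \emph{Birkhoff plane} in $\mt$, on which a finite index subgroup of $A$ acts cocompactly. The plane consists of the corner flow lines and a continuous section of $\Theta$ over each lozenge.
\end{enumerate}
\end{property}

\begin{property}[\cite{Fen99,Fen12,Bon23,BM25}]\label{circle}
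There is a $G$-equivariant compactification $\OB=\OO\cup\partial\OO$ to a closed disk, with the following properties.
\begin{enumerate}
\item Each ray converges to an \emph{endpoint} in $\partial\OO$, and each open arc of $\partial\OO$ contains endpoints of uncountably many leaves. Rays at one point with disjoint tails have different endpoints. Two rays have the same endpoint exactly when a finite sequence of perfect fits joins them.
\item Leaves that are not separated from each other in their leaf space are periodic, and are joined by a finite chain of leaves making perfect fits. There are finitely many $G$-orbits of such leaves. An infinite family of pairwise non-separated leaves accumulates in $\OB$ only at ideal corners of a scalloped region, and these are not endpoints of rays.
\end{enumerate}
\end{property}

\begin{definition}
Sharing an endpoint generates an equivalence relation on the set of all stable and unstable leaves. Its equivalence classes are called \emph{classes}. For a finite class $\KK$, let $E(\KK)$ be its set of endpoints and $\overline\KK\subset\OB$ the union of its leaves and endpoints. A point $x\in\OO$ is \emph{simple} if the classes of $s(x)$ and $u(x)$ are finite and distinct.
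\end{definition}

\begin{remark}\label{classes}
Suppose that $g\neq1$ fixes $y$ and its rays. By uniqueness of perfect fits, $g$ preserves all leaves in the classes of $s(y)$ and $u(y)$. So these leaves are periodic and pass through vertices of $\TT(y)$. In a $g$-invariant perfect fit, $g$ expands both rays or contracts both. Hence the two classes are distinct, and \emph{$y$ is simple if $\TT(y)$ is finite}.

If a ray makes perfect fits on both sides, then the other two leaves are non-separated, hence periodic. So at an endpoint of a non-periodic leaf there ends at most one other leaf, and it makes a perfect fit with the first.
\end{remark}

\subsection*{Organization of the article}
Section \ref{S2} proves (1)$\Rightarrow$(3). Section \ref{S3} studies limits of leaves and of lozenges, and Section \ref{S4} contains the distance estimates; neither assumes (3). Section \ref{S5} proves (3)$\Rightarrow$(2). Section \ref{S6} proves Corollary \ref{plugs} and discusses examples.

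\section{Infinite free homotopy classes and quasigeodesic behavior}\label{S2}

\begin{proposition}\label{easy}
A quasigeodesic pseudo-Anosov flow is homotopically finite.
\end{proposition}

\begin{proof}
Suppose that distinct closed orbits $\alpha_1,\alpha_2,\dots$ have lifts fixed by one element $g\ne1$. After passing to a subsequence, they are nonsingular and have (other) lifts in a common rectangle. Then the stable leaf $W_i\subset M$ of $\alpha_i$ meets the unstable leaf of every $\alpha_j$, so it accumulates on all of $W_j$. Hence each $W_i$ is dense in $F=\overline{\bigcup_j W_j}$.

The points of $F$ whose orbits come closer than $1/k$ to $\alpha_i$ therefore form an open dense subset of $F$. By Baire's theorem some orbit has every $\alpha_i$ in its closure. This orbit satisfies $|\sigma|\le C\,d(\sigma)+C$ for some $C$, and by taking limits so does every $\alpha_i$.

Let $\tau_i$ be the period of $\alpha_i$, let $p_i$ lie on its $g$-invariant lift, and fix $o\in\mt$. Then
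\[
n\tau_i\le C\,d(p_i,g^np_i)+C\le Cn\,d(o,go)+2C\,d(o,p_i)+C .
\]
So $\tau_i\le C\,d(o,go)$ for all $i$. But only finitely many closed orbits have period below a given bound.
\end{proof}

\section{Limits of leaves and strings of lozenges}\label{S3}

All statements in this section remain true with stable and unstable exchanged.

\subsection{Limits in the compactified orbit space}

\begin{lemma}\label{limit}
Let $l_n$ be regular stable leaves whose closures converge to $\Lambda$ in the Hausdorff topology of $\OB$. Either $\Lambda$ is one ideal point, or it is the closure of a union of stable faces whose leaves lie in one class. In the second case, any endpoint of a ray that belongs to $\Lambda$ is an endpoint of one of these faces, and if some face lies in a non-periodic leaf then it is the only face.
\end{lemma}

\begin{proof}
The set $\Lambda$ is connected, and $\Lambda\cap\OO$ is a union of faces of pairwise equal or non-separated leaves. We show that $\Lambda$ contains no open arc $J$ of $\partial\OO$.

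Suppose it does. A face ending in $J$ has points of $J$ on both sides, so $l_n$ crosses it for large $n$. Thus no stable ray ends in $J$. Let $r$ be an unstable ray ending in $J$. Any regular stable leaf crossing $r$ has $J$, and hence $l_n$ for large $n$, on its far side. So $l_n$ meets $r$ for large $n$, at points that go to infinity.

Take two unstable rays ending at different points of $J$, and a segment $I$ of some $l_m$ joining them. Every unstable ray leaving $I$ on the side of $J$ ends in $J$. So the rectangles between $I$ and $l_n$ exhaust all these rays. This is a product region, a contradiction.

A nondegenerate continuum has no nonempty totally disconnected open subset. Hence $\Lambda$ is a point or is the closure of $\Lambda\cap\OO$. The rest follows from Property \ref{circle}(2).
\end{proof}

In particular, let $\KK$ be a finite class. If $\Lambda$ meets $E(\KK)$, or meets a stable leaf of $\KK$, then $\Lambda\subset\overline\KK$.

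\begin{lemma}\label{deep}
Let $H_1\supset H_2\supset\cdots$ be half-planes with disjoint boundaries, infinitely many stable and infinitely many unstable. Then their closures in $\OB$ intersect in a single ideal point, which is not in $E(\KK)$ for any finite class $\KK$.
\end{lemma}

We call an ideal point obtained in this way \emph{deep}.

\begin{proof}
Suppose that $\bigcap H_n\neq\emptyset$, and take a boundary point $z$ of this set in $\OO$. The stable faces $\partial H_n$ accumulate on a whole face through $z$, so we may choose $z$ nonsingular. But stable and unstable faces passing close to $z$ meet. So the closures intersect in a closed arc or a point of $\partial\OO$.

Let $r$ be a ray without singular points that ends there, at $c$. If $c$ is not an endpoint of any $\partial H_n$, then $r$ crosses $\partial H_n$ for all large $n$. This is impossible for the faces in the foliation of $r$. So $c$ is an endpoint of some $\partial H_n$, and by nesting it is an endpoint of all later ones. Thus the class of $r$ is infinite. Also no ray ends in the interior of the arc, so the arc is a point.
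\end{proof}

\subsection{Strings of lozenges}

A point is \emph{aperiodic} if neither of its leaves is periodic. A \emph{directed point} is a nonsingular point $x$ with a choice of one of its four quadrants. We draw this quadrant to the northeast, with stable leaves horizontal, and speak of the north and east rays of $x$. Directions can be compared inside a rectangle or a lozenge. Convergence of directed points includes convergence of directions.

If the chosen quadrant contains a lozenge with corner $x$, we denote it by $L(x)$. It consists of the points whose stable leaf meets the open north ray of $x$ and whose unstable leaf meets the open east ray. Its other corner, when nonsingular, is directed by the quadrant opposite to $L(x)$ and denoted by $\eta x$. We say that $x$ \emph{starts an infinite string} if $\eta^ix$ is defined for all $i\ge0$. By Remark \ref{classes}, if $x$ is aperiodic then so is $\eta x$, and no two lozenges with corner $x$ share a side.

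\begin{lemma}\label{lozenge}
Let $x$ be an aperiodic directed point.
\begin{enumerate}
\item If every stable leaf through the north ray meets every unstable leaf through the east ray, then $L(x)$ exists.
\item If $x_n\to x$, and the $L(x_n)$ exist and have sides in regular leaves, then $L(x)$ exists and $\eta x_n\to\eta x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Lambda$ be a limit of regular stable leaves that cross the north ray at points tending to its endpoint $e$. As there are no product regions, $\Lambda$ meets the unstable leaves through a dense subset of the east ray. By Lemma \ref{limit} and Remark \ref{classes}, $\Lambda$ is the closure of a single non-periodic leaf $S$, which makes a perfect fit with the north ray. By Property \ref{hyp}(1), $S$ meets all unstable leaves through the open east ray.

In the same way, regular unstable leaves going out along the east ray converge to the closure of a leaf $V$ that makes a perfect fit with that ray. They all meet $S$, so the closures of $S$ and $V$ intersect. If they did so at an ideal point, then $s(x)$, $u(x)$, $S$ and $V$ would bound a triple ideal quadrilateral. Hence $S$ meets $V$, and we have a lozenge.

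(2) Let $l$ be a stable leaf through the open north ray of $x$, and $l'$ an unstable leaf through the open east ray. For large $n$ they cross the corresponding rays of $x_n$, so they meet. Thus $L(x)$ exists by (1). Define $S$, $V$ and $e$ as above.

By Lemma \ref{limit}, the north endpoint of $u(x_n)$ tends to $e$. The leaf $s(\eta x_n)$ shares this endpoint and meets $l'$. The leaf $l'$ crosses $S$, so it does not end at $e$. Hence every limit of the leaves $s(\eta x_n)$ contains $e$ and is not a point, so it is the closure of $S$. Likewise $u(\eta x_n)\to V$, and so $\eta x_n\to\eta x$.
\end{proof}

A \emph{return} of $x$ is a sequence of distinct elements $h_n$ with $h_nx\to x$ as directed points. This does not depend on the direction chosen. For $p$ on $x$ there are then times $t_n$ with $h_n\ft_{t_n}(p)\to p$ and $|t_n|\to\infty$. The return is \emph{forward} if $t_n\to+\infty$ and \emph{backward} if $t_n\to-\infty$. We call $x$ \emph{recurrent} if it has returns of both kinds. For a forward return of an aperiodic point, Property \ref{hyp}(3) gives:
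\begin{itemize}
\item[$(\dagger)$] if a stable leaf $l$ meets an open unstable ray at $x$, then for large $n$ the leaves $h_n^{-1}l$ meet this ray, at points tending to $x$.
\end{itemize}

\begin{lemma}\label{recurrent}
A recurrent aperiodic point $x$ is simple or, with a suitable direction, starts an infinite string.
\end{lemma}

\begin{proof}
Suppose that a stable ray at $x$ makes a perfect fit. Direct $x$ so that this is the east ray and the perfect fit is on its north side. There is an initial segment $J$ of the north ray such that every stable leaf through $J$ meets every unstable leaf through the east ray.

Take a forward return, and leaves $l,l'$ crossing the open north and east rays. For large $n$, the leaf $h_n^{-1}l$ meets $J$ by $(\dagger)$, and $h_n^{-1}l'$ meets the east ray. So $l$ meets $l'$, and $L(x)$ exists by Lemma \ref{lozenge}(1). Backward returns do the same for unstable rays. Thus every perfect fit made by a leaf of $x$ comes from a lozenge with corner $x$.

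By Lemma \ref{lozenge}(2), a return of $x$ is also a return of $\eta x$. No subsequence is forward for both points. Otherwise, for a stable leaf $l$ crossing $L(x)$, the leaves $h_n^{-1}l$ would approach both stable sides of $L(x)$, by $(\dagger)$. Likewise no subsequence is backward for both. So $\eta x$ is recurrent.

By induction $\TT(x)$ is a string of lozenges, with consecutive corners $x_i$ and $x_0=x$. The class of $s(x)$ consists of the leaves $s(x_i)$ with $i$ even and $u(x_i)$ with $i$ odd. The class of $u(x)$ consists of the other leaves through the corners. All these leaves are distinct, since the leaves of $x_i$ separate the earlier corners from the later ones. If the string is finite, then $x$ is simple.
\end{proof}

Let $x$ be aperiodic and start an infinite string. Let $H^s(x)$ and $H^u(x)$ be the half-planes bounded by $s(x)$ and $u(x)$ that contain the chosen quadrant. Then
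\[
H^s(x)\supset H^u(\eta x)\supset H^s(\eta^2x)\supset\cdots,
\]
and Lemma \ref{deep} gives a deep point $c(x)$. We write $x\prec x'$ if $x'$ lies in $L(x)$ and has the same direction as $x$. This holds whenever $x$ and $x'$ lie in a common rectangle with the same direction and $x'$ is strictly northeast of $x$.

\begin{proposition}\label{sameend}
Let $x$ be aperiodic and start an infinite string. If $h\in G$ and $hx$ is close enough to $x$ as a directed point, then $h$ fixes $c(x)$.
\end{proposition}

\begin{proof}
We must show that $c(hx)=c(x)$.

\vskip .08in
\noindent\textbf{Case I:} $x\prec kx$ for some $k\in G$.

Suppose that $z\prec z'$ and that both points start infinite strings. The leaves of $\eta z$ cross the north and east rays of $z'$, so $z'\prec\eta z$. By induction
\[
H^s(\eta^iz)\supset H^s(\eta^iz')\supset H^s(\eta^{i+1}z),
\]
and $c(z)=c(z')$. If $hx$ is close to $x$, then $hx\prec kx$. Therefore $c(hx)=c(kx)=c(x)$.

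\vskip .08in
\noindent\textbf{Case II:} No two translates of $x$ are related by $\prec$.

\emph{The orbit $Gx$ does not accumulate at a periodic point.} Suppose that $k_nx\to w$ with $w$ periodic. We may assume that the $k_nx$ lie in the interior of one rectangle with corner $w$, with the same direction. If they are directed toward $w$ or away from $w$, then $k_nx$ and $k_mx$ are related by $\prec$ for $m\gg n$. For the other two directions, take $g\ne1$ fixing $w$ and its rays. Then $k_nx$ and $gk_nx$ are related by $\prec$ for large $n$, by Property \ref{hyp}(2). Either way we have a contradiction.

Let $X$ be the closure of $Gx$ in the space of directed points. A closed $G$-invariant subset of $\OO$ that meets a periodic leaf contains its periodic point. So all points of $X$ are aperiodic. By Lemma \ref{lozenge}(2) they start infinite strings, and each $\eta^i$ is continuous on $X$.

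For a rectangle $R$ with a chosen direction, let $X_R$ be the set of points of $X$ in $R$ with that direction. None is strictly northeast of another, so this compact set is totally ordered from southeast to northwest. A \emph{gap} is a pair of consecutive points. Being a gap depends only on the possibly degenerate rectangle spanned by the pair, so it is a $G$-invariant notion.

\emph{Every gap close enough to $x$ lies on a leaf.} Otherwise there are gaps tending to $x$ that span nondegenerate rectangles. Follow the flow lines through such a rectangle forward until its unstable side has grown to a fixed small size. The times needed tend to infinity, so the sizes of the stable sides tend to zero. After translating and passing to a subsequence, the gaps converge to the two ends of a nondegenerate segment in a regular unstable leaf. None of them lies on a leaf, so infinitely many are distinct. They belong to one set $X_R$, and their projections to the vertical side of $R$ have overlapping interiors. This is impossible for distinct gaps.

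Now let $R$ be a small rectangle around $x$ in which all gaps lie on leaves. We claim that if $z,z'\in X_R$ and $z'$ comes after $z$, then
\begin{equation}\label{nest}
H^s(\eta^{2i}z')\subset H^s(\eta^{2i}z)\qquad\text{for all } i\ge0 .
\end{equation}
This gives $c(z')=c(z)$ and finishes the proof.

Suppose that aperiodic points $v,v'$ start infinite strings, lie in a common rectangle with the same direction, and satisfy $H^s(v')\subset H^s(v)$. Then $H^u(\eta v')\subset H^u(\eta v)$. If $s(v')=s(v)$, this is uniqueness of perfect fits. If not, $s(v')$ crosses $L(v)$ and enters $H^u(\eta v)$. The leaf $u(\eta v')$ shares the east endpoint of $s(v')$, so it lies in $H^u(\eta v)$. Since $H^u(\eta v')$ is its side away from $s(v')$, the inclusion follows. The same statement holds with $s$ and $u$ exchanged.

Fix $i$. If $z,z'$ are close enough, then by continuity $\eta^jz$ and $\eta^jz'$ lie in a common rectangle with the same direction for each $j\le 2i$. The same is true if $z,z'$ lie on one leaf, because then so do $\eta^jz$ and $\eta^jz'$. In both situations \eqref{nest} follows from the previous paragraph. Any two points of $X_R$ are joined by a finite monotone sequence in which each step is either that short or a gap. This proves \eqref{nest}.
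\end{proof}

\section{Distance estimates in the universal cover}\label{S4}

\begin{definition}
A point $x\in\OO$ is a \emph{point of progress} if its orbit in $M$ meets an open set $B$ with the following property. There is $C$ such that the projection of every flow segment $\sigma$ spends time at most $C\,d(\sigma)+C$ in $B$.
\end{definition}

\begin{proposition}\label{toral}
Every point $x$ of a toral lozenge is a point of progress.
\end{proposition}

\begin{proof}
Let $\Pi$ be the Birkhoff plane. It separates $\mt$. A flow line in one of its lozenges meets $\Pi$ exactly once, and passes from one side to the other. Take a compact neighborhood $B$ of $x\cap\Pi$ that projects into the lozenge and lies within flow time $1$ of $\Pi$.

Suppose that $\sigma$ visits $g_1B,\dots,g_nB$ in this order, at times at least $3$ apart. The planes $g_k\Pi$ with $1<k<n$ are crossed at different times. So they are distinct, and each separates the endpoints of $\sigma$. A unit ball meets a bounded number of translates of $\Pi$. Hence $n\le C\,d(\sigma)+C$, which bounds the time that $\sigma$ spends in $GB$.
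\end{proof}

The key estimate of the article is the following.

\begin{proposition}\label{key}
Every simple point is a point of progress.
\end{proposition}

For the rest of this section, $x$ is simple and $p\in\mt$ lies on $x$. Let $\KK^+$ and $\KK^-$ be the classes of $s(x)$ and $u(x)$. The sets $E^\pm=E(\KK^\pm)$ are finite and disjoint.

\subsection{Dynamics on the circle at infinity}

\begin{lemma}\label{pairs}
Let $w,w'$ be opposite corners of a rectangle, and let $R$ be any rectangle. Only finitely many $g\in G$ satisfy $gw,gw'\in R$.
\end{lemma}

\begin{proof}
Suppose that distinct elements $g_n$ do, and take $q$ on $w$. Then $g_nq=\ft_{t_n}(q_n)$ with $q_n$ in a compact set and $|t_n|\to\infty$. Say $t_n\to+\infty$, and let $w''=s(w)\cap u(w')$. Since $g_nw''\in R$, Property \ref{hyp}(3) shows that the distance from $g_nq$ to $g_nw''$ tends to $0$. But this distance is a positive constant. The case $t_n\to-\infty$ is symmetric.
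\end{proof}

\begin{lemma}\label{northsouth}
Let $U^\pm$ be open neighborhoods of $E^\pm$ in $\partial\OO$. There are a neighborhood $B$ of $p$ and $\tau>0$ such that
\[
g(\partial\OO\setminus U^-)\subset U^+
\]
whenever a flow segment of duration at least $\tau$ runs from $B$ to $gB$.
\end{lemma}

\begin{proof}
Otherwise there are $p_n,q_n\to p$, times $t_n\to+\infty$ and distinct elements $g_n$ with $\ft_{t_n}(p_n)=g_nq_n$, together with ideal points $e_n$ such that
\[
e_n\to e\notin E^-,\qquad g_ne_n\to e'\notin E^+ .
\]
By Helly's selection theorem we may assume that $g_n$ and $g_n^{-1}$ converge pointwise on $\partial\OO$.

Call a regular leaf $l$ \emph{attracted} if the leaves $g_nl$ accumulate only in $\overline{\KK^+}$. For this it is enough that some subsequence of them accumulate at a point of $E^+$. Indeed, Lemma \ref{limit} then puts the pointwise limits of the endpoints in $E^+$, and we can apply that lemma to every subsequence.

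\begin{claim}\label{spread}
If infinitely many leaves of one foliation through a rectangle are attracted, then so are all but finitely many regular leaves of the other foliation through it.
\end{claim}

Suppose, say, that the rectangle is crossed by distinct attracted stable leaves $l_1,l_2,\dots$ and by distinct regular unstable leaves $l_1',l_2',\dots$ that are not attracted. Put $w_i=l_i\cap l_i'$. The sequence $(g_nw_i)_n$ accumulates only in $\overline{\KK^+}$, and not in $E^+$. Pass to a diagonal subsequence. Then each $(g_nw_i)_n$ converges to a point on a stable face of $\KK^+$, from within a fixed half-plane bounded by that face.

There are finitely many such half-planes, so two indices $i\ne j$ have the same one. A thin rectangle along the face contains both $g_nw_i$ and $g_nw_j$ for large $n$. This contradicts Lemma \ref{pairs} and proves the claim.

We may assume that all $\Theta(q_n)$ lie in one rectangle. Let $l$ be a regular stable leaf through it, and put $z_n=l\cap u(\Theta(q_n))$. By Property \ref{hyp}(3), the distance from $g_n^{-1}p_n$ to the flow line $z_n$ tends to $0$. So $g_nz_n\to x$, and $l$ is attracted by Lemma \ref{limit}.

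The nonsingular points of $\OO$ form a connected set, covered by the interiors of countably many rectangles. Repeated use of Claim \ref{spread} now shows that all but countably many leaves are attracted. So $\lim g_n\xi\in E^+$ for a dense set of $\xi\in\partial\OO$. Reversing time, $\lim g_n^{-1}\xi\in E^-$ for a dense set of $\xi$.

Choose a closed arc $J$ disjoint from $E^-$, with $e$ in its interior, whose endpoints belong to the first dense set. The arc $g_nJ$ contains $g_ne_n$, and its endpoints stay away from $e'$. So it contains a fixed neighborhood of $e'$ for all large $n$. A point $\xi$ of the second dense set in this neighborhood has $g_n^{-1}\xi\in J$ for large $n$, a contradiction.
\end{proof}

\begin{corollary}\label{nodeep}
A nontrivial element $h$ cannot fix both a simple point and a deep point.
\end{corollary}

\begin{proof}
Suppose that $h$ fixes $x$ and a deep point $c$. By Lemma \ref{deep}, we can choose $U^\pm$ missing $c$. Lemma \ref{northsouth} applies to a large positive or negative power of $h$, which therefore moves $c$ into $U^+$.
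\end{proof}

\subsection{Counting nested neighborhoods}

\begin{proof}[Proof of Proposition \ref{key}]
Choose closed neighborhoods $Z^\pm$ of $\overline{\KK^\pm}$ in $\OB$ whose intersection is a compact subset of $\OO$. Cover this intersection by rectangles $R_1,\dots,R_m$, and put $N=m+1$.

By Lemma \ref{limit} there are disjoint open neighborhoods $U^\pm$ of $E^\pm$ such that any regular leaf with an endpoint in $U^\pm$ lies in $Z^\pm$. By the same lemma, $x$ has a neighborhood $W$ such that regular stable leaves meeting $W$ have both endpoints in $U^+$, and regular unstable leaves meeting $W$ have both endpoints in $U^-$. Take $B$ and $\tau$ from Lemma \ref{northsouth}. We may assume that $B$ is compact and that its $\epsilon$-neighborhood projects into $W$, for some $\epsilon>0$.

Let $\sigma$ be a flow segment. Choosing greedily, we find visits of $\sigma$ to $g_1B,\dots,g_nB$, at increasing times at least $\tau$ apart, such that $\sigma$ spends time at most $n\tau$ in $GB$. We must show that $n\le C\,d(\sigma)+C$. All constants below are independent of $\sigma$.

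The elements $g_k$ are distinct, since $U^+\cup U^-\neq\partial\OO$. Moreover
\[
g_{k+1}U^+\ \subset\ \partial\OO\setminus g_{k+1}U^-\ \subset\ g_kU^+ .
\]
For a regular leaf $l$, let $\nu(l)$ be the number of $k$ such that $l$ has an endpoint in $g_kU^+$. The inclusions give
\begin{equation}\label{highlow}
l\subset g_kZ^+\ \text{ if } k\le\nu(l),\qquad l\subset g_kZ^-\ \text{ if } k\ge\nu(l)+2 .
\end{equation}

A \emph{grid} is a finite set $F$ of regular leaves through a common rectangle, with at least $N$ leaves from each foliation. Let $\lo(F)\le\hi(F)$ be the $N$-th smallest and the $N$-th largest values of $\nu$ on $F$, counted with multiplicity.

\begin{claim}\label{grid}
For each grid $F$ there is $D$ with $\hi(gF)-\lo(gF)\le D$ for all $g\in G$.
\end{claim}

Consider $k$ with $\lo(gF)+2\le k\le\hi(gF)$, and discard the at most $|F|$ values $\nu(l)+1$ with $l\in gF$. Each leaf of $gF$ is then \emph{high}, meaning $\nu\ge k$, or \emph{low}, meaning $\nu\le k-2$. There are at least $N$ of each kind. Let $a^+,a^-$ be the numbers of high and low stable leaves, and $b^+,b^-$ the numbers of high and low unstable leaves. Then
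\[
\min(a^+,b^-)+\min(a^-,b^+)\ge N,
\]
because each of the four possible sums is at least $N$.

So $gF$ contains $N$ crossing pairs, each of one high and one low leaf, with no leaf used twice. By \eqref{highlow} their crossing points lie in $g_k(Z^+\cap Z^-)$. Two of them lie in the same $g_kR_j$, and they are opposite corners of a rectangle. By Lemma \ref{pairs}, $g_k^{-1}g$ belongs to a finite set that depends only on $F$. As the $g_k$ are distinct, this bounds the number of values of $k$ and proves the claim.

If $F\subset F'$ are grids, then $\lo(F')\le\lo(F)\le\hi(F)\le\hi(F')$. Using overlapping rectangles, we can join any two grids by a finite sequence in which each grid contains or is contained in the next. So for any grids $F,F'$, the difference $\lo(gF)-\lo(gF')$ is bounded independently of $g$. Fix a grid $F_0$, and apply this to $F_0$ and its translates by generators of $G$. We find that
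\[
\psi(g)=\lo(gF_0)
\]
is Lipschitz for the word metric, with a constant independent of $\sigma$.

It remains to evaluate $\psi$ at the ends of $\sigma$. Fix a compact set $K$ with $GK=\mt$. Cover $\Theta(K)$ by finitely many rectangles, and fix a grid through each. Take $t_0$ from Property \ref{hyp}(3) for $K$, $\epsilon$ and these rectangles, and choose $k_0$ with $(k_0-1)\tau\ge t_0$. We may assume that $n\ge k_0$.

Say that $\sigma$ starts in $gK$ and lies over $gR$, where $R$ is one of these rectangles, with grid $F$. Each unstable leaf $l$ of $gF$ meets the stable leaf of $\sigma$ in $gR$. The flow line of intersection passes within $\epsilon$ of $g_{k_0}B$. So $l$ meets $g_{k_0}W$, both its endpoints lie in $g_{k_0}U^-$, and $\nu(l)<k_0$. Hence $\lo(gF)<k_0$, and $\psi(g)\le C$.

Say that $\sigma$ ends in $g'K$. The symmetric argument with stable leaves gives $\hi(g'F')>n-k_0$ for one of the fixed grids $F'$. Hence $\psi(g')\ge n-C$. The word distance from $g$ to $g'$ is at most linear in $d(\sigma)$, and the required bound on $n$ follows.
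\end{proof}

\section{Analysis of the flow lines}\label{S5}

In this section $\Phi$ is homotopically finite, and we prove that it is uniformly quasigeodesic. Both properties are unchanged by finite covers.

A pseudo-Anosov flow in a Seifert manifold or a torus bundle is, up to finite covers and orbit equivalence, a geodesic flow or a suspension \cite{BaF13}. These are uniformly quasigeodesic \cite{CF22,Zeg93}. In all other cases, geometrization allows us to pass to an orientable finite cover whose JSJ pieces are hyperbolic or are products $S\times S^1$ \cite{AFW15}. Here $S$ is an orientable surface with nonempty boundary and $\chi(S)<0$. We allow $M$ itself to be hyperbolic.

Lifts of pieces to $\mt$ are called \emph{chambers}, and lifts of JSJ tori are called \emph{walls}. They are the vertices and edges of the Bass-Serre tree. Let $G_P$ be the stabilizer of a chamber $P$, and $A_T\cong\ZZ^2$ that of a wall $T$. A Seifert chamber has a central fiber element $f_P\in G_P$, and the groups of two distinct walls of $P$ intersect in $\langle f_P\rangle$. The fibers of adjacent Seifert chambers are independent. Every $\ZZ^2$ subgroup lies in some $G_P$, and it lies in a wall group if $P$ is hyperbolic.

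A \emph{slope} is a commensurability class of infinite cyclic subgroups of $G$. It is \emph{periodic} if it is the slope of the stabilizer of a point of $\OO$. All points with a given slope lie in one tree $\TT(y)$. If this is a slope of $A_T$, then $A_T$ preserves the tree. As vertex stabilizers are cyclic, $A_T$ preserves a line in it. So by Property \ref{trees}(2):
\begin{itemize}
\item[$(\ddagger)$] $A_T$ has at most two periodic slopes, and only one unless it preserves a scalloped line.
\end{itemize}
Call a periodic point \emph{peripheral} if its slope is a slope of a wall group. Let $\Gamma\subset M$ be the union of the corresponding closed orbits. By $(\ddagger)$ and homotopical finiteness, $\Gamma$ consists of finitely many closed orbits.

\subsection{Flow lines away from the JSJ tori}

\begin{lemma}\label{periodic}
Let $y$ be periodic and not simple. Then a nontrivial element of $\Stab(y)$ lies in a $\ZZ^2$ subgroup. Except when $y$ lies over one of finitely many closed orbits, $\TT(y)$ is a toral line with nonsingular vertices, and the two lozenges at each vertex lie in opposite quadrants.
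\end{lemma}

\begin{proof}
The tree $\TT(y)$ is infinite, by Remark \ref{classes}. An element taking one vertex to another preserves the tree. So by homotopical finiteness, the stabilizer of the tree has finitely many orbits of vertices. It therefore contains an element $k$ that translates a line. The kernel of the action is infinite cyclic and normal, so together with $k^2$ it generates a copy of $\ZZ^2$.

If the tree has a singular vertex, or two lozenges sharing a side, then it contains the periodic point of a singular or non-separated leaf. There are finitely many $G$-orbits of such trees, and each gives finitely many closed orbits. In all other cases the lozenges at a vertex lie in opposite quadrants, so the tree is the axis of $k$.
\end{proof}

\begin{lemma}\label{aperprog}
Every recurrent aperiodic point $x$ is a point of progress.
\end{lemma}

\begin{proof}
By Proposition \ref{key} and Lemma \ref{recurrent}, we may assume that $x$ starts an infinite string. Take a return $(h_n)$, with fixed points $y_n\to x$. For large $n$, the element $h_n$ fixes $c(x)$ by Proposition \ref{sameend}. So $y_n$ is not simple, by Corollary \ref{nodeep}.

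Since $x$ is not periodic, $y_n$ eventually avoids the exceptions in Lemma \ref{periodic}. It is then a corner of toral lozenges in two opposite quadrants. For large $n$ these are the northeast and southwest quadrants. Otherwise Lemma \ref{lozenge}(2) would give a lozenge at $x$ sharing a side with $L(x)$.

If $x\prec kx$ for some $k\in G$, then $kx\in L(y_n)$ for large $n$, and Proposition \ref{toral} applies. If there is no such $k$, then $h_nx$ is strictly northwest or southeast of $x$, because it is not on a leaf of $x$. The element $h_n$ preserves directions near $x$, so it fixes the rays at $y_n$. It expands one leaf of $y_n$ and contracts the other. Hence $x$ is strictly northeast or southwest of $y_n$. Thus $x$ lies in a toral lozenge, and Proposition \ref{toral} applies again.
\end{proof}

\begin{lemma}\label{perprog}
Every periodic point $y$ that is not peripheral is a point of progress.
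\end{lemma}

\begin{proof}
We may assume that $y$ is not simple. By Lemma \ref{periodic}, some $g\ne1$ in $\Stab(y)$ lies in $G_P=\pi_1(S)\times\ZZ$ for a Seifert chamber $P$. Its image in $\pi_1(S)$ is neither trivial nor peripheral.

Give $S$ a hyperbolic metric with geodesic boundary. The axis of the image of $g$ is crossed by the axis of some $k\in\pi_1(S)$. Let $\Pi_0\subset P$ be the vertical plane over the axis of $k$. The group $A=\langle k,f_P\rangle$ acts on it cocompactly, and contains no nontrivial power of $g$. So the two ends of the flow line $y$ go arbitrarily far from $\Pi_0$, on opposite sides.

Let $\Pi$ be a Birkhoff plane for $A$. As $M$ is aspherical, $\Pi$ and $\Pi_0$ are homotopic by a homotopy with bounded tracks. So a long segment of $y$ has odd intersection number with $\Pi$. Thus $y$ meets $\Pi$ and is not contained in it. Hence $y$ lies in a toral lozenge.
\end{proof}

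\begin{proposition}\label{concentrate}
Let $\sigma_n$ be flow segments with $|\sigma_n|\to\infty$ and $d(\sigma_n)/|\sigma_n|\to0$. Then for every neighborhood of $\Gamma$, the projection of $\sigma_n$ spends time $o(|\sigma_n|)$ outside it.
\end{proposition}

\begin{proof}
Let $\mu$ be a weak limit of the normalized time measures on the projected segments. It is an invariant probability measure. It vanishes on the open sets in the definition of progress, so its support contains no orbit of a point of progress.

Apply Poincar\'e recurrence in the fourfold cover of the nonsingular part of $M$ given by the directions. It shows that almost every point lies on a closed orbit or is recurrent. A recurrent point on a periodic leaf is periodic. So $\mu$ is carried by closed orbits, by Lemma \ref{aperprog}, and then by $\Gamma$, by Lemma \ref{perprog}. This holds for every weak limit.
\end{proof}

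If $M$ is hyperbolic then $\Gamma$ is empty, and the proof of (3)$\Rightarrow$(2) is already complete.

\subsection{Flow lines near the JSJ tori}

The next two lemmas prevent cancellation. The first plays the role of the disjointness of the bad regions in \cite{CF22}.

\begin{lemma}\label{once}
There is $\epsilon>0$ such that no flow line passes within $\epsilon$ of two distinct peripheral flow lines with the same slope.
\end{lemma}

\begin{proof}
Suppose that $z$ passes within $\epsilon$ of two such flow lines $y,y'$. For small $\epsilon$, the leaf $s(z)$ meets $u(y)$ and $u(y')$, and $u(z)$ meets $s(y)$ and $s(y')$. If a vertex $v$ of $\TT(y)$ lay between $y$ and $y'$, then $s(v)$ or $u(v)$ would separate the leaves of $y$ from those of $y'$. This is impossible. So $y$ and $y'$ are the corners of a lozenge $L$, and $z\in L$.

Let $g\ne1$ fix $y$ and its rays. Choose product coordinates $(\xi,\zeta)\in\RR^2$ on $L$ in which $y$ is at $(-\infty,-\infty)$, the corner $y'$ is at $(+\infty,+\infty)$, and $g$ translates by $\pm(1,-1)$. The function $\xi+\zeta$ is $g$-invariant, negative near $y$ and positive near $y'$.

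The group $\langle g\rangle$ acts cocompactly on the flow lines $y$ and $y'$. So for small $\epsilon$, the point $z$ has one $\langle g\rangle$-translate near $y$ and another near $y'$, a contradiction. There are finitely many $G$-orbits of such lozenges, so one $\epsilon$ works for all.
\end{proof}

\begin{lemma}\label{slopes}
Let the wall $T$ separate a Seifert chamber $P$ from a chamber $P'$.
\begin{enumerate}
\item $A_T$ has at most one periodic slope other than that of $f_P$.
\item If $P'$ is also Seifert, then every periodic slope of $A_T$ is that of $f_P$ or of $f_{P'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $f\ne1$ \emph{free} if its slope is not periodic. We use axes in the stable leaf space \cite[Section 3]{Fen03}. For leaves $l,l'$, let $[l,l']$ consist of $l$, $l'$ and the leaves separating them. It is a finite union of closed intervals, so its natural linear order is complete. The axis $\Ax(f)$ of a free element is the set of leaves $l$ that separate $f^{-1}l$ from $fl$. It equals $\bigcup_n[f^nl,f^{n+1}l]$ for any such $l$. The centralizer of $f$ preserves the axis and its order. The same holds for unstable leaves.

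By $(\ddagger)$, the lemma follows from the next two statements.

\vskip .05in
\noindent\emph{(a) If $f_P$ is free, then $A_T$ preserves no scalloped line.}

Otherwise $f_P$ acts freely on the line of stable leaves crossing the scalloped region, so this line is its axis. The same is true for the unstable leaves. Then $G_P$ preserves the scalloped region. This is impossible, since $G_P$ contains a nonabelian free group.

\vskip .05in
\noindent\emph{(b) If $P'$ is Seifert, then $f_P$ and $f_{P'}$ are not both free.}

Suppose that they are. Both act by nontrivial translations on the line of lozenges preserved by $A_T$. Let $\gamma\in A_T$ be a nontrivial element fixing this line pointwise. By (a) the line is not scalloped. So it has a vertex $v$ such that $s(v)$ separates the earlier lozenges from the later ones, and a vertex $w$ such that $u(w)$ does the same.

The $A_T$-translates of $s(v)$ lie on the axes of both fibers, and are cofinal in both directions. So the two axes are one ordered set $\mathcal A$, preserved by $G_P$ and $G_{P'}$. The forward half-planes of the $A_T$-translates of $s(v)$ and $u(w)$ define a deep point $c$. It is determined by the forward end of $\mathcal A$, so $G_P$ and $G_{P'}$ fix it.

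Choose $k\in G_P\setminus A_T$ and $k'\in G_{P'}\setminus A_T$. The elements $g=k\gamma k^{-1}$ and $g'=k'\gamma k'^{-1}$ fix leaves $l$ and $l'$ of $\mathcal A$; say $l\le l'$. Replacing them by their inverses if necessary, we have $gl'\le l'$ and $g'l\ge l$. Then $h=gg'$ maps $[l,l']$ into itself and preserves the order. By completeness it fixes a leaf, hence a point $y\in\OO$.

The element $\gamma$ is not a power of either fiber, so neither $g$ nor $g'$ lies in $A_T$. Their fixed sets in the Bass-Serre tree are thus on opposite sides of the edge $T$. So $h$ translates a line in that tree, and no nontrivial power of $h$ lies in a $\ZZ^2$ subgroup. By Lemma \ref{periodic}, $y$ is simple. But $h$ fixes $c$, which contradicts Corollary \ref{nodeep}.
\end{proof}

\subsection{Quasigeodesic behavior in the whole manifold}

Give the walls equivariant Euclidean structures, with displacement vectors in $A_T\otimes\RR$ and norm $|\cdot|$. Choose the product structures so that the fiber coordinate of a Seifert chamber is affine on each of its walls, and the fibers there are straight lines. For a wall of $P$, let $\|\cdot\|_P$ be this norm if $P$ is hyperbolic, and the quotient seminorm modulo $\RR f_P$ if $P$ is Seifert.

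\begin{lemma}[Osin]\label{osin}
There is $C$ with the following property. Let $\alpha_1\beta_1\cdots\alpha_k\beta_k$ be a closed curve in a chamber $P$, where the $\beta_i$ lie in pairwise distinct walls and have displacement vectors $b_i$. Then
\[
\sum_i\|b_i\|_P\le C\sum_i\bigl(1+\operatorname{length}(\alpha_i)\bigr).
\]
If $P$ is Seifert, the lengths may be measured after projecting to the base.
\end{lemma}

\begin{proof}
For a cycle in the relative Cayley graph of a relatively hyperbolic group, the total word length of the isolated peripheral components is at most linear in the length of the cycle. This is \cite[Lemma 2.27]{Osi06}, combined with linearity of the relative Dehn function. Apply it to $G_P$ relative to its cusp groups, or to $\pi_1(S)$ relative to its boundary groups. Approximate each $\alpha_i$ by a word in the finite generating set and each $\beta_i$ by one peripheral edge. These edges are isolated because the walls are distinct.
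\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (2)$\Rightarrow$(1) is trivial, and (1)$\Rightarrow$(3) is Proposition \ref{easy}. Assume (3), and suppose that (2) fails. Then there are flow segments $\sigma=\sigma_n$ with $|\sigma_n|>n\,d(\sigma_n)+n$, and Proposition \ref{concentrate} applies to them.

Fix a large number $\lambda$. Below, the constants $C$ and $c_0>0$ are independent of $\lambda$ and $n$, and $o(|\sigma|)$ refers to $n\to\infty$ with $\lambda$ fixed.

\vskip .08in
\noindent\textbf{Straightening.}
Cut $\sigma$ into blocks of duration $\lambda$ and one shorter remainder. Call a block \emph{tame} if at each time it is within $\epsilon$ of the corresponding point on a peripheral flow segment of duration $\lambda$. Here $\epsilon$ comes from Lemma \ref{once}. Any block whose projection meets a small enough neighborhood of $\Gamma$ is tame. So the tame blocks have total duration $|\sigma|-o(|\sigma|)$.

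Each peripheral flow line $y$ is at uniformly bounded distance from a model line with the same slope. If this is the slope of a fiber $f_P$, take a fiber in the interior of $P$. Otherwise take a straight line in a wall. Replace each tame block by a \emph{special segment} of the model line, oriented like $y$ and of length at least $c_0\lambda$, together with two connecting arcs of bounded length. Close up the path by a shortest arc between the endpoints of $\sigma$.

We obtain a closed curve $z$. Its special segments have total length
\begin{equation}\label{lower}
\Sigma\ \ge\ c_0|\sigma|-o(|\sigma|).
\end{equation}
The walls have disjoint collars of uniform width. So each remaining arc can be replaced by a concatenation of \emph{ordinary arcs}, each in one chamber, whose number and total length are at most $C(1+\text{length})$. Let $z_P$ be the $1$-chain formed by the ordinary arcs and fiber segments in $P$. Let $\kappa_P$ be the number of all these, plus the length of the ordinary ones. Then
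\begin{equation}\label{cost}
\kappa:=\sum_P\kappa_P\ \le\ C|\sigma|/\lambda+o(|\sigma|).
\end{equation}

Let $t_P\in\RR$ be the total signed length of the special fiber segments in $P$. Let $w_T$ be the sum of the displacement vectors of the special segments in $T$. By Lemma \ref{once}, all special segments of a given slope point the same way. By $(\ddagger)$, at most two slopes occur in a wall. As there are finitely many $G$-orbits of walls,
\begin{equation}\label{nocancel}
\Sigma\ \le\ C\sum_T|w_T|+\sum_P|t_P| .
\end{equation}

\vskip .08in
\noindent\textbf{Displacements in the walls.}
For a wall $T$ of $P$, let $\sum_i n_iq_i$ be the part of the $0$-chain $\partial z_P$ that lies in $T$. Since $T$ separates $\mt$ and $z$ is closed, $\sum_i n_i=0$. So this expression defines a vector $v_{P,T}\in A_T\otimes\RR$. If $T$ lies between $P$ and $P'$, then $\partial z=0$ gives
\begin{equation}\label{balance}
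v_{P,T}+v_{P',T}+w_T=0 .
\end{equation}

Unless $z_P$ is all of $z$, in which case all $v_{P,T}$ vanish, it is a sum of paths from walls to walls. View these paths as the directed edges of a graph whose vertices are the walls of $P$. Each vertex has as many incoming as outgoing edges, so the graph splits into simple directed cycles. Close up each cycle by chords in its walls, which are distinct. The displacement vectors of the chords in $T$ add up to $-v_{P,T}$. Fiber segments project to points of the base, so Lemma \ref{osin} gives
\begin{equation}\label{chamber}
\sum_{T\subset\partial P}\|v_{P,T}\|_P\le C\kappa_P .
\end{equation}

Put $e_T=\|v_{P,T}\|_P+\|v_{P',T}\|_{P'}$. We deduce from \eqref{balance} that
\begin{equation}\label{wall}
|w_T|+|v_{P,T}|+|v_{P',T}|\le Ce_T .
\end{equation}
There are three cases.
\begin{itemize}
\item If $P$ and $P'$ are hyperbolic, this is immediate.
\item Suppose that $P$ is Seifert and $P'$ is hyperbolic. By Lemma \ref{slopes}(1), $w_T$ lies on a fixed line different from $\RR f_P$. So $|w_T|\le C\|w_T\|_P\le Ce_T$. Also $|v_{P',T}|\le e_T$, and \eqref{balance} bounds $|v_{P,T}|$.
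\item If both are Seifert, then $w_T=0$ by Lemma \ref{slopes}(2), so $v_{P,T}=-v_{P',T}$. The fibers are independent, so $\|\cdot\|_P+\|\cdot\|_{P'}$ is a norm.
\end{itemize}

\vskip .08in
\noindent\textbf{Displacements along the fibers.}
In a Seifert chamber, integrate the differential of the fiber coordinate over $z_P$. This coordinate is affine on the walls, so
\[
|t_P|\le C\kappa_P+C\sum_{T\subset\partial P}|v_{P,T}| .
\]
Together with \eqref{nocancel}, \eqref{chamber} and \eqref{wall}, this gives $\Sigma\le C\kappa$. Now use \eqref{lower} and \eqref{cost}, divide by $|\sigma|$, and let $n\to\infty$. We get $c_0\le C/\lambda$, which is false for large $\lambda$. This proves Theorem \ref{main}.
\end{proof}

\section{Comments on examples and a question}\label{S6}

\begin{proof}[Proof of Corollary \ref{plugs}]
If the condition fails in a plug, then (3) fails in $M$. Conversely, assume the condition, and suppose that the fixed points of some $g\ne1$ give infinitely many closed orbits. After taking a power, $g$ fixes all vertices and rays of their tree.

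By Remark \ref{classes}, $g$ translates one corner of each lozenge forward along the flow, and the other backward. Every closed orbit has nonnegative intersection number with the union of the tori, cooriented by the flow. So $g$ has intersection number zero, and none of these closed orbits meets the tori. Infinitely many of them lie in one plug $M_i$.

Transverse tori are incompressible \cite{Bru93}, so they split $G$ as a graph of groups. By hypothesis, infinitely many conjugacy classes of $\pi_1(M_i)$ consist of $G$-conjugates of $g^{\pm1}$. If two elements of a vertex group are conjugate in $G$ but not in the vertex group, then each is conjugate in the vertex group into an edge group. So some torus group contains infinitely many conjugates of $g^{\pm1}$.

As in $(\ddagger)$, this group has at most two periodic slopes. Hence there is an element $a\neq1$ of periodic slope with $ka^mk^{-1}=a^n$ and $|m|\neq|n|$, for some $k\in G$. But $k$ preserves the tree of this slope, so it normalizes the infinite cyclic group acting trivially on the tree. This forces $|m|=|n|$, a contradiction. So (3) holds, and Theorem \ref{main} applies.
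\end{proof}

\begin{enumerate}
\item \textbf{Plugs derived from suspensions.} Such a plug lies in a mapping torus. Periodic orbits that are homotopic in the plug have the same degree over the circle, so there are finitely many of them. Hence every Anosov flow glued from these plugs is uniformly quasigeodesic. When each plug is attracting or repelling, this is the main theorem of \cite{CF22}. Here a plug may have both entrance and exit tori, and flow lines may cross the gluing tori infinitely often.
\vskip .08in
\item \textbf{Graph manifolds.} The condition of Corollary \ref{plugs} holds for a plug with finitely many closed orbits. So the Bonatti-Langevin flow \cite{BL94} and the totally periodic Anosov flows \cite{BaF15} are uniformly quasigeodesic. The same is true for Anosov flows that mix these plugs with those in (1).
\vskip .08in
\item \textbf{$\RR$-covered flows.} By \cite{BF17}, an $\RR$-covered Anosov flow has an infinite free homotopy class unless it is, up to finite covers and orbit equivalence, a suspension or a geodesic flow. So these are the only quasigeodesic ones. This uses only the elementary half of Theorem \ref{main}. It shows that the non-algebraic $\RR$-covered flows in graph manifolds, such as those of \cite{HT80}, are not quasigeodesic, contrary to a conjecture made in \cite{BF17}.
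\end{enumerate}

\subsection{Future questions}
Theorem \ref{main} reduces the quasigeodesic property to a condition on periodic orbits, but it does not describe the flows for which that condition fails. In the setting of Section \ref{S5}, the proof of Lemma \ref{slopes} shows that it fails whenever two adjacent Seifert chambers have free fibers. For Anosov flows in hyperbolic manifolds, it fails exactly in the $\RR$-covered case \cite{Fen94,Fen22}. This suggests the following question.

\begin{question}
Let $M$ be as in Section \ref{S5}. Suppose that $\Phi$ is not quasigeodesic, and that no two adjacent Seifert chambers have free fibers. Must the group of some hyperbolic chamber preserve a properly embedded line in the stable leaf space?
\end{question}

\end{document}
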